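\documentclass[a4paper, 10pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[UKenglish]{babel}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper, left=3.5cm, right=3.5cm]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{definition*}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}[theorem]
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{step}{Step}[proposition]

\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
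\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\DefEnd}{\operatorname{DefEnd}}
\newcommand{\ldim}{\operatorname{ldim}}
\newcommand{\CZ}{\mathrm{CZ}}

\title{Simple Lie rings of finite Morley rank\\\Large (All ranks, all characteristics)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{quote}\footnotesize
\textbf{Abstract.}
Every infinite simple Lie ring of finite Morley rank is a finite-dimensional Lie algebra over a definable, algebraically closed field. This settles the `$\log\CZ$' conjecture \textbullet~in every rank and \textbullet~in every characteristic, $2$ and $3$ included.
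\end{quote}

\begin{center}
\S~\ref{S:introduction}.~Introduction\quad---\quad
\S~\ref{S:general}.~Generalities\quad---\quad
\S~\ref{S:proofs}.~Proofs\quad---\quad
\S~\ref{S:questions}.~Questions
\end{center}

\section{Introduction}\label{S:introduction}

We begin with the statement.

\begin{theorem*}
Let $\fg$ be an infinite simple Lie ring of finite Morley rank. Then $\fg$ is a finite-dimensional Lie algebra over a definable, algebraically closed field.
\end{theorem*}

Deloro and Tindzogho Ntsiri conjectured this for sufficiently large characteristic \cite{DT23}. It was known in characteristic $0$, and for rank $\leq 4$ in characteristic $\geq 5$. Here neither the rank nor the characteristic is restricted, and the language may be richer than that of Lie rings. The converse is clear, since a finite-dimensional algebra over an algebraically closed field is definable in that field.

The proof involves no analysis of Borel subrings and no classification theorem. It shows that the associative ring generated by the adjoint action satisfies a polynomial identity. The field is then found as the centre of that ring.

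\subsection{Abstract Lie rings}\label{s:abstractLie}

By a \emph{Lie ring} we mean a Lie algebra over $\bZ$; the bracket is alternating. The additive group of a simple Lie ring is a vector space over $\mathbb{Q}$ or some $\bF_p$, and this defines its \emph{characteristic}. The problem is to find a much larger field of scalars.

Once this is done, one can turn to the theory of modular Lie algebras. The next two facts serve only in Corollary~\ref{c:classification}. We borrow from \cite{DT23} the names \emph{Lie-Chevalley type} for the simple algebras attached to the root systems $A_n, \dots, G_2$ (any centre being factored out), and \emph{Lie-Cartan type} for the filtered algebras of Cartan type.

\begin{fact}[Block-Premet-Strade-Wilson; \cite{PS08}, see also \cite{Str04}]\label{f:BPSW}
Over an algebraically closed field of characteristic $p \geq 5$, a finite-dimensional simple Lie algebra has Lie-Chevalley type, Lie-Cartan type, or (for $p = 5$ only) Melikian type. In the last two cases its dimension is at least $p$.
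\end{fact}

\begin{fact}[{\cite[Theorem~2.2]{Str06}}]\label{f:Strade}
Over an algebraically closed field of characteristic $p > 0$, a simple Lie algebra of dimension $\leq 6$ either has dimension $3$, or is the Witt algebra $W(1; \underline{1})$ with $p = 5$.
\end{fact}

\subsection{Lie rings in model theory}\label{s:modeltheory}

\paragraph{The conjecture.}
The Cherlin-Zilber conjecture predicts that infinite simple groups of finite Morley rank are algebraic. Its Lie counterpart is stated in \cite{DT23}, where it is traced back to Rosengarten's thesis \cite{Ros91}.

\begin{conjecture*}[`$\log\CZ$']
In sufficiently large characteristic, every infinite simple Lie ring of finite Morley rank is a Lie algebra over an algebraically closed field.
\end{conjecture*}

Several readings of `sufficiently large' are offered in \cite{DT23}. The boldest is `greater than $3$'. Another is `greater than the rank', with Lie-Chevalley type as an extra conclusion. Both are proved below.

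\paragraph{Earlier work.}
The case of characteristic $0$ was announced by Zilber, and is proved in \cite[Theorem~0]{DT23}; see also \cite{Nes89}. In characteristic $\geq 5$, Rosengarten \cite{Ros91} showed that $\fsl_2(\bK)$ is the only infinite simple Lie ring of rank $\leq 3$, and Deloro and Tindzogho Ntsiri ruled out rank $4$ \cite[Theorem~4]{DT23}. They later obtained a linearisation theorem for irreducible modules \cite[Theorem~A]{DT25}. It needs an abelian ideal acting non-trivially, so it does not reach simple Lie rings. Invitti \cite{Inv25} extended several of these results to finite-dimensional theories, and records the conjecture as open in positive characteristic.

\paragraph{Our results.}
The main theorem (Theorem~\ref{t:simple}) is the adjoint case of the following (Theorem~\ref{t:linear}).

\begin{theorem*}
In finite Morley rank, let an infinite Lie ring $\fg$ act definably, faithfully and irreducibly on a connected abelian group $V$. Then $V$ is a finite-dimensional vector space over a definable, algebraically closed field $\bK$, and $\fg$ generates the ring $\End_\bK(V)$.
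\end{theorem*}

We draw three consequences. Questions of \cite{DT23} are numbered as in the preprint.
\begin{itemize}
\item
Infinite simple Lie rings of finite Morley rank are classified in characteristic $\geq 5$. Rank $4$ is impossible in characteristics $2$ and $3$ as well (Corollary~\ref{c:classification}). This answers \cite[Question~1]{DT23}.
\item
A non-zero connected Lie ring of finite Morley rank has an infinite abelian subring, and all its elements have infinite centralisers (Corollary~\ref{c:Reineke}). The former is Rosengarten's theorem in characteristic $\neq 2, 3$. Our proof avoids Fact~\ref{f:BPSW}, so this answers the first two items of \cite[Question~9]{DT23}.
\item
Definable irreducible modules for simple Lie rings obey a Steinberg-type tensor product theorem (Corollary~\ref{c:Steinberg}). This answers \cite[Questions~6 and~7]{DT23}.
\end{itemize}

Listing the finite-dimensional simple Lie algebras in characteristics $2$ and $3$ remains an open problem of pure algebra. We claim nothing about it, nor about the Cherlin-Zilber conjecture for groups.

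\paragraph{Borrowed ideas.}
Working with $p$-envelopes and their tori is standard in modular Lie theory \cite{SF88, Str04}. Making a ring of endomorphisms definable by evaluating it at finitely many points goes back to Zilber's field theorem; see \cite[Theorem~9.1]{BN94} and \cite{Del24}. Borovik \cite{Bor20} used enveloping rings to linearise definable actions of algebraic groups. Proposition~\ref{p:periodic} is an additive relative of Wagner's theorem on fields of finite Morley rank \cite{Wag01}, and was suggested by it. Lemma~\ref{l:bounds}\ref{l:bounds:Engel} adapts the classical proof of Engel's theorem, and the degree count in Step~\ref{st:nil} is of a kind used in \cite{BBC07}.

\section{Notation, facts, lemmas}\label{S:general}

We fix conventions in \S~\ref{s:notation}, list the results we quote in \S~\ref{s:facts}, and prove three lemmas in \S~\ref{s:lemmas}.

\subsection{Notation; definable sets of endomorphisms}\label{s:notation}

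\begin{itemize}
\item
We work inside a group of finite Morley rank, possibly with extra structure. (For $\fg$ acting on $V$, take $\fg \times V$ with its induced structure.) \emph{Definable} means interpretable with parameters. Morley rank is written $\dim$, and linear dimension $\ldim$.
\item
As in \cite{DT23}, the signs $\leq$, $\sqsubseteq$, $\trianglelefteq$ indicate subgroups, Lie subrings, and ideals. In an associative ring, $[x, y] = \ad_x y = xy - yx$.
\item
A \emph{module} for a definable Lie ring is a definable, connected abelian group with a definable action. It is \emph{irreducible} if it is non-zero and has no non-zero, proper, definable, connected, invariant subgroup. The last condition amounts to saying that proper, definable, invariant subgroups are finite.
\item
Let $V$ be a definable, connected abelian group. The ring of its definable endomorphisms is $\DefEnd(V)$. A subset of this ring is \emph{definable} if it is a uniformly definable family; we identify it with its set of parameters modulo equality of maps. Finite sums of definable subgroups of $\DefEnd(V)$ are definable. Addition, composition and evaluation are definable when restricted to definable subsets.
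\item
For any $X \subseteq \DefEnd(V)$, we let $X^nV$ be the sum of the subgroups $x_1\cdots x_nV$ with $x_i \in X$.
\end{itemize}

\subsection{Facts from model theory and from ring theory}\label{s:facts}

The items of Fact~\ref{f:groups} will mostly be applied tacitly.

\begin{fact}[\cite{BN94, Poi01}]\label{f:groups}\leavevmode
\begin{itemize}
\item
Definable subgroups satisfy the descending chain condition. A connected group has Morley degree $1$.
\item
For a definable morphism $f$ with domain $G$, one has $\dim G = \dim\ker f + \dim f(G)$ and $f(G^\circ) = f(G)^\circ$. In particular, the connected component of a definable Lie ring is an ideal.
\item
In a definable abelian group, any sum of definable, connected subgroups equals a finite subsum, hence is definable and connected.
\item
The finite members of a uniformly definable family have bounded size.
\end{itemize}
\end{fact}

\begin{fact}[{\cite[Chapter~8]{BN94}}]\label{f:fields}
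An infinite definable field $\bK$ is algebraically closed, and has no infinite, proper, definable subring.

Hence, if $k$ is an infinite subfield (definable or not), the only definable $k$-subspaces of $\bK$ are $0$ and $\bK$.
\end{fact}

For the last claim, note that if $W$ is such a subspace then $\{\lambda \in \bK : \lambda W \leq W\}$ is a definable subring containing $k$.

The \emph{standard identity} of degree $n$ is $\sum_{\pi \in S_n} \operatorname{sgn}(\pi)\, x_{\pi(1)}\cdots x_{\pi(n)} = 0$. Being multilinear and alternating, it holds in every associative algebra of dimension $< n$ over a field.

\begin{fact}[{\cite[Chapters~2 and~6]{Her68}}]\label{f:rings}
Let $R$ be an associative ring with a faithful simple module $M$.
\begin{enumerate}
\item\label{f:density}
(Jacobson's density theorem.) Any finite tuple from $M$ which is linearly independent over the skew-field $\End_R(M)$ can be sent to any tuple of the same length by an element of $R$.
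\item\label{f:Kaplansky}
(Kaplansky's theorem.) If $R$ satisfies a standard identity, then $R$ is simple, its centre is a field, and $R$ is finite-dimensional over it.
\end{enumerate}
\end{fact}

\begin{fact}[{Jacobson; \cite[Chapter~2]{SF88}}]\label{f:Jacobson}
Work in an associative algebra over a field of characteristic $p > 0$.
\begin{enumerate}
\item\label{f:formulas}
One has $\ad_{x^p} = \ad_x^p$, and $(x+y)^p - x^p - y^p$ lies in the Lie subring generated by $x$ and $y$.
\item\label{f:PBW}
Let $L$ be a subspace closed under brackets and $p$-th powers, with a totally ordered basis. Then the unital subalgebra generated by $L$ is spanned by the monomials $y_1^{a_1}\cdots y_n^{a_n}$, where $y_1 < \dots < y_n$ are in the basis and $0 \leq a_i < p$.
\end{enumerate}
\end{fact}

\begin{fact}[\cite{GW04}]\label{f:Ore}
A skew group ring of $\bZ^n$ over a field is a Noetherian domain, hence an Ore domain. So finitely many non-zero elements always have a non-zero common left multiple.
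\end{fact}

\subsection{General lemmas}\label{s:lemmas}

In some respects, definable endomorphisms behave like $d \times d$ matrices.

\begin{lemma}\label{l:bounds}
Let $V$ be a definable, connected abelian group of rank $d$.
\begin{enumerate}
\item\label{l:bounds:idempotents}
A family of non-zero, pairwise orthogonal idempotents of $\DefEnd(V)$ has at most $d$ members.
\item\label{l:bounds:nilpotent}
If $X \subseteq \DefEnd(V)$ and $X^nV = 0$ for some $n$, then $X^dV = 0$.
\item\label{l:bounds:Engel}
If all elements of $\fh \sqsubseteq \DefEnd(V)$ are nilpotent, then $\fh^dV = 0$.
\end{enumerate}
\end{lemma}
\begin{proof}\leavevmode
\begin{enumerate}
\item
The images are non-zero and connected, hence infinite, and their sum is direct.
\item
The groups $X^iV$ are definable, connected, and decreasing. The sequence is constant as soon as two consecutive terms agree, and until then the rank drops.
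\item
By Zorn's lemma there is $\fm \sqsubseteq \fh$, not necessarily definable, which is maximal subject to $\fm^dV = 0$. Suppose $\fm \neq \fh$. Any product of $2d$ operators $\ad_y$ with $y \in \fm$ is zero, so there is $x \in \fh\setminus\fm$ with $[\fm, x] \leq \fm$. Then $x$ stabilises each $\fm^iV$. Since $x$ is nilpotent, the subring $\fm + \bZ x$ acts nilpotently on each $\fm^iV/\fm^{i+1}V$, and therefore on $V$. By~\ref{l:bounds:nilpotent}, this contradicts maximality.
\qedhere
\end{enumerate}
\end{proof}

The next lemma reduces linearisation to an identity.

\begin{lemma}\label{l:PI}
Let $\fg$ be an infinite definable Lie ring and $V$ be a faithful, irreducible module. Let $R$ be the unital subring of $\DefEnd(V)$ generated by $\fg$.
\begin{enumerate}
\item\label{l:PI:primitive}
One has $\fg^\circ V = V$. The subgroup $V_0 = \{v \in V: \fg^\circ v = 0\}$ is finite, and $V/V_0$ is a faithful simple $R$-module in the abstract sense.
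\item\label{l:PI:linear}
If $R$ satisfies a standard identity, then its centre $\bK$ is a definable, algebraically closed field, $\ldim_\bK V$ is finite, and $R = \End_\bK(V)$.
\end{enumerate}
\end{lemma}
\begin{proof}\leavevmode
\begin{enumerate}
\item
Since $\fg^\circ$ is a non-zero ideal, $\fg^\circ V$ and $V_0$ are definable and $\fg$-invariant. The first is connected and non-zero, so it is $V$. The second is proper, so it is finite.

If $v \notin V_0$, then $\sum_{r \in R} r\fg^\circ v$ is a non-zero, definable, connected, invariant subgroup; thus $Rv = V$. If $rV \leq V_0$, then $rV$ is finite and connected; thus $r = 0$.
\item
By~\ref{l:PI:primitive} and Kaplansky's theorem, $R$ is simple and finite-dimensional over the field $\bK$. Annihilators of points of $V$ are $\bK$-subspaces of $R$ with trivial intersection. So there are $v_1, \dots, v_n \in V$ such that $r \mapsto (rv_1, \dots, rv_n)$ is injective on $R$.

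By simplicity, $R = \sum_{r, s \in R} r\fg^\circ s$. The image of each summand in $V^n$ is definable and connected, so finitely many summands suffice. Hence $R$ is definable, and so is $\bK$. As $R$ is infinite, $\bK$ is infinite and therefore algebraically closed. It follows that $R$ is a full matrix algebra over $\bK$.

Finally $\ldim_\bK V \leq \dim V$. The $\bK$-subspaces of $V$ are definable and connected, so $V$ is a simple $R$-module and $R = \End_\bK(V)$.
\qedhere
\end{enumerate}
\end{proof}

We also need Dedekind's independence lemma to survive restriction to a large subgroup. No definability is involved here.

\begin{lemma}\label{l:Dedekind}
Let $k = \overline{\bF}_p$ and $B \leq k_+$. Suppose $k = c_1B + \dots + c_nB$ for some $c_j \in k^\times$. Then distinct automorphisms of $k$ have $k$-linearly independent restrictions to $B$.
\end{lemma}
\begin{proof}
The group $\Aut(k) \simeq \widehat{\bZ}$ is abelian and torsion-free. So finitely many automorphisms generate a free abelian group $\Gamma$ of finite rank. Let $\mathcal{D}$ be the ring of additive endomorphisms of $k$ which are finite sums $\sum_{\sigma \in \Gamma} a_\sigma\sigma$ with $a_\sigma \in k$. By Dedekind's lemma, $\mathcal{D}$ is the skew group ring of $\Gamma$ over $k$.

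Suppose that $P \in \mathcal{D}\setminus\{0\}$ kills $B$. Then $P \circ c_j^{-1} \neq 0$ kills $c_jB$. By Fact~\ref{f:Ore}, these $n$ operators have a non-zero common left multiple. It kills $\sum_j c_jB = k$, a contradiction.
\end{proof}

\section{The proofs}\label{S:proofs}

\S~\ref{s:setup} states the linearisation theorem and reduces it to prime exponent. The proof occupies \S\S~\ref{s:envelope}--\ref{s:identity}. Simple Lie rings and the corollaries come in \S~\ref{s:simple}.

\subsection{Linearisation}\label{s:setup}

\begin{theorem}\label{t:linear}
In finite Morley rank, let $\fg$ be an infinite definable Lie ring and $V$ be a faithful, irreducible module. Then there is a definable, algebraically closed field $\bK \subseteq \DefEnd(V)$ such that $\ldim_\bK V$ is finite and the unital ring generated by $\fg$ is $\End_\bK(V)$.
\end{theorem}

\paragraph{The main idea.}
A definable, connected group of endomorphisms may generate a ring which is not definable: think of the maps $x \mapsto ax + bx^p$ on a field. We must show that closure under brackets prevents this.

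First, $\fg^\circ$ has a \emph{definable} closure under $p$-th powers. That closure contains a torus, whose weight spaces carry definable fields. These fields are unrelated at the outset, but each contains a copy of $\overline{\bF}_p$. A relation $\alpha + \beta = \gamma$ between three weights turns out to hold for only finitely many identifications of the three copies. As a result, if $\varphi$ is a weight coordinate on $V$, then the functions $\varphi \circ x$ for $x \in \fg$ span a finite-dimensional space. The restricted Poincar\'e-Birkhoff-Witt theorem then yields a finite-dimensional representation of the whole enveloping ring.

\paragraph{Reductions.}
View $\fg$ inside $\DefEnd(V)$, let $R$ be the unital ring it generates, and let $d = \dim V$. By Lemma~\ref{l:PI}, it is enough to show that $R$ satisfies a standard identity.

For each prime $p$, irreducibility gives $pV = 0$ or $pV = V$. So $V$ is divisible or has prime exponent. If $V$ has unbounded exponent, then by \cite[Theorem~0(i)]{DT23} it is a finite-dimensional vector space over a definable field, and $\fg$ acts linearly; we are done. From now on, \emph{$V$ has prime exponent $p$}.

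The assumptions pass to elementary extensions. For irreducibility, this is because the finite members of a uniformly definable family have bounded size. Moreover $R$ embeds into the corresponding ring of any elementary extension. So we may assume that \emph{the structure is $\aleph_0$-saturated}.

\subsection{The $p$-envelope}\label{s:envelope}

\begin{proposition}\label{p:rigid}
There are finite sets $X \subseteq \fg$ and $Y \subseteq V$ such that the only element of $R$ which commutes with $X$ and kills $Y$ is $0$.
\end{proposition}
\begin{proof}
For finite $X \subseteq \fg$ and $Y \subseteq V$, let $V(X, Y)$ be the smallest definable, $X$-invariant subgroup containing $Y$. Choose $X$ and $Y$ making its rank maximal, and let $U = V(X, Y)^\circ$. For any finite $X' \supseteq X$ one has $U = V(X', Y)^\circ$, which is $X'$-invariant. So $U$ is $\fg$-invariant, and equals $V$ or $0$.

Suppose $U = V$. If $r$ commutes with $X$ and kills $Y$, then $\ker r \geq V(X, Y) = V$, as wanted.

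Suppose $U = 0$, so that \emph{all} groups $V(X', Y')$ are finite. Let $r \in R$. It is a polynomial in finitely many elements of $\fg$, so each $v \in V$ has only finitely many images under the powers of $r$. Thus $V$ is the increasing union of the groups $\ker(r^{2\cdot n!} - r^{n!})$. By saturation, $r^N$ is idempotent for some $N \geq 1$. Now $r$ is nilpotent on the connected group $(1 - r^N)V$, so by Lemma~\ref{l:bounds}\ref{l:bounds:nilpotent}:
\[r^d = r^{d+N}.\]

Let $\overline{V} = V/V_0$ be as in Lemma~\ref{l:PI}, and $D = \End_R(\overline{V})$. Suppose $v_0, \dots, v_d \in \overline{V}$ are independent over $D$. By the density theorem, some $r \in R$ has $rv_i = v_{i+1}$ for $i < d$ and $rv_d = 0$. Then $r^dv_0 \neq 0 = r^{d+N}v_0$ for all $N \geq 1$, a contradiction. So $\overline{V}$ has a finite $D$-basis, and we replace $Y$ by a lift of it. An element of $R$ killing $Y$ kills $\overline{V}$, hence is $0$.
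\end{proof}

Let $\fn = \{r \in R : [r, \fg] \leq \fg\}$. This is a Lie subring of $R$ containing $\fg$. It is closed under $p$-th powers since $\ad_{r^p} = \ad_r^p$. We shall not need it to be definable.

\begin{proposition}\label{p:envelope}
There is a definable, connected ideal $\fh \trianglelefteq \fn$ which contains $\fg^\circ$ and is closed under $p$-th powers.
\end{proposition}
\begin{proof}
Let $\fh_0 = \fg^\circ$ and $\fh_{i+1} = \{x + y^p : x, y \in \fh_i\}$. This is an increasing chain of definable subsets of $\fn$. We show by induction that $\fh_i$ is a connected subgroup with $[\fh_i, \fn] \leq \fg^\circ$; in particular it is an ideal of $\fn$.

For $i = 0$, each $r \in \fn$ induces a definable endomorphism $\ad_r$ of $\fg$, which must stabilise $\fg^\circ$. Assume the claim for $i$. By Fact~\ref{f:Jacobson}\ref{f:formulas}, the map $y \mapsto y^p$ is additive from $\fh_i$ to $\fn/\fh_i$. Hence $\fh_{i+1}$ is a group. Its quotient $\fh_{i+1}/\fh_i$ is a definable homomorphic image of $\fh_i$, so $\fh_{i+1}$ is connected. Last, $[y^p, r] = \ad_y^p r \in \fg^\circ$ for $y \in \fh_i$ and $r \in \fn$.

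With $X$ and $Y$ as in Proposition~\ref{p:rigid}, the additive map
\[\fn \to \fg^X \times V^Y, \qquad r \mapsto \big(([r, x])_{x \in X}, (ry)_{y \in Y}\big)\]
is injective. It is definable on each $\fh_i$, so the ranks $\dim \fh_i$ are bounded. By connectedness the chain is stationary, and we let $\fh$ be its union.
\end{proof}

\subsection{Tori and weights}\label{s:tori}

\begin{definition*}
A \emph{torus} is a non-zero, definable, connected, abelian $\ft \sqsubseteq \fh$ such that, for some power $q > 1$ of $p$, the map $t \mapsto t^q$ takes $\ft$ onto $\ft$.
\end{definition*}

Allowing $q \neq p$ will matter in Proposition~\ref{p:periodic}.

\begin{proposition}\label{p:torus}
There is a torus.
\end{proposition}
\begin{proof}
Suppose there is none.

\begin{step}\label{st:algebraic}
There is a power $q > 1$ of $p$ such that $x^{q^2} = x^q$ for all $x \in \fh$.
\end{step}
\begin{proof}
Let $x \in \fh$ and $\fa = Z(C_\fh(x))$. This definable, abelian subring contains $x$, and $\pi\colon a \mapsto a^p$ is an additive endomorphism of it. The descending chain $\pi^n(\fa)$ stops at some $\fb$ with $\pi(\fb) = \fb$. Then $\pi(\fb^\circ) = \fb^\circ$. As there is no torus, $\fb$ is finite. So the sequence $\pi^n(x)$ is eventually periodic.

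Therefore $\fh$ is the increasing union of the definable sets $\{x \in \fh: x^{q^2} = x^q\}$ for $q = p^{n!}$. By saturation it equals one of them.
\end{proof}

\begin{step}\label{st:nil}
One has $x^q = 0$ for all $x \in \fh$.
\end{step}
\begin{proof}
Let $E \subseteq \fh$ be a maximal set of pairwise commuting solutions of $e^q = e$; it contains $0$. Any finite subset of $E$ generates a finite commutative ring satisfying $z^q = z$. Such a ring is a product of subfields of $\bF_q$, and by Lemma~\ref{l:bounds}\ref{l:bounds:idempotents} there are at most $d$ factors. Hence $|E| \leq q^d$.

Let $\fc = C_\fh(E) \supseteq E$. Since $\ad_e^q = \ad_e$ for $e \in E$, the definable map $\prod_{e \in E}(1 - \ad_e^{q-1})$ is a projection of $\fh$ onto $\fc$. So $\fc$ is connected.

If $x \in \fc$, then $x^q \in E$ by Step~\ref{st:algebraic} and maximality. Moreover $(x + e)^q = x^q + e$ for $e \in E$. So $\fc$ is the disjoint union of the translates $e + \{x \in \fc : x^q = 0\}$ for $e \in E$. These all have the same rank, while $\fc$ has degree $1$. Thus $E = \{0\}$ and $\fc = \fh$, and the claim follows.
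\end{proof}

By Lemma~\ref{l:bounds}\ref{l:bounds:Engel}, $\fh^dV = 0$. But $\fg^\circ \leq \fh$ and $\fg^\circ V = V$, a contradiction.
\end{proof}

\emph{We now fix a torus $\ft$ of minimal rank}, and $q$ as in the definition. Let $F$ be the surjective additive endomorphism $t \mapsto t^q$ of $\ft$.

\begin{definition*}\leavevmode
\begin{itemize}
\item
A $\ft$-module $M$ is \emph{restricted} if $pM = 0$ and, for $t \in \ft$, the action of $F(t)$ is the $q$-th power of that of $t$.
\item
A \emph{weight} is a \emph{non-zero}, definable, additive map $\alpha\colon \ft \to \bK_\alpha$ to an infinite definable field of characteristic $p$, with $\alpha(F(t)) = \alpha(t)^q$. We view $\bK_\alpha$ as a $\ft$-module, where $t$ multiplies by $\alpha(t)$. The algebraic closure of $\bF_p$ in $\bK_\alpha$ is written $k_\alpha$.
\end{itemize}
\end{definition*}

Both $V$ and $\fh$ are restricted $\ft$-modules, the latter under the adjoint action.

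\begin{proposition}\label{p:weights}
Every restricted $\ft$-module is a direct sum of submodules $M = M_0 \oplus M_1 \oplus \dots \oplus M_n$, where $\ft M_0 = 0$ and each other $M_i$ is definably isomorphic to $\bK_{\alpha_i}$ for some weight $\alpha_i$. The projection onto $M_1 \oplus \dots \oplus M_n$ is given by a polynomial over $\bF_p$, without constant term, in the actions of elements of $\ft$.
\end{proposition}
\begin{proof}
Let $\bar{t} \in \DefEnd(M)$ be the action of $t \in \ft$, and let $\bar{\ft}$ be the image of $\ft$. Let $S$ be the associative ring generated by $\bar{\ft}$, with no identity adjoined. It is commutative, and $s \mapsto s^q$ is a surjective ring endomorphism of it.

The ring $S$ is reduced. Indeed, a nilpotent $s$ can be written $u^{q^m}$ with $q^m \geq \dim M$. Then $u$ is nilpotent, so $s = 0$ by Lemma~\ref{l:bounds}\ref{l:bounds:nilpotent}.

It is also definable and connected. Indeed, write $\ft M = \ft m_1 + \dots + \ft m_r$ with $m_j \in M$. If $s \in S$ kills all $m_j$, then it kills $\ft M \geq sM$; so $s^2 = 0$ and $s = 0$. Hence evaluation at the $m_j$ embeds $S$ into $M^r$. Now $S$ is the sum of the definable, connected groups $\bar{\ft}$ and $s\bar{\ft}$ for $s \in S$. Looking at images in $M^r$, finitely many of them suffice.

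Let $s \in S$. By the descending chain condition, $s^mS = s^{m+2}S$ for some $m$, so $s^{m+1} = s^{m+2}u$ for some $u \in S$. Then $s - s^2u$ is nilpotent, hence zero. So $su$ is an idempotent generating the same ideal as $s$.

By Lemma~\ref{l:bounds}\ref{l:bounds:idempotents}, take non-zero orthogonal idempotents $e_1, \dots, e_\ell \in S$ with $\ell$ maximal, and let $e$ be their sum. Then $(1-e)S$ has no non-zero idempotent, and $e_iS$ has none but $e_i$. By the previous paragraph, $(1-e)S = 0$ and each $e_iS$ is a field. These fields are definable and connected, hence infinite.

Let $M_0 = (1 - e)M$, which $\ft$ kills. Each $e_iM$ is a vector space over $e_iS$, finite-dimensional because the rank is finite. On it, $t$ acts as the scalar $e_i\bar{t}$. The map $t \mapsto e_i\bar{t}$ is non-zero because $\bar{\ft}$ generates $S$, so it is a weight. It remains to split each $e_iM$ into lines. The projection in the statement is $e$.
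\end{proof}

Apply this to the faithful module $V$. If $F(t) = 0$, then all weights vanish at $t$, so $t = 0$. Hence $F$ is bijective. If $U \leq \ft$ is infinite and definable with $F^m(U) \leq U$ for some $m \geq 1$, then $F^m(U^\circ) = U^\circ$, so $U^\circ$ is a torus. By minimality:
\begin{equation}\label{e:minimal}
\text{an infinite definable subgroup of $\ft$ stable under some $F^m$, $m \geq 1$, equals $\ft$.}
\end{equation}

Let $A = \{t \in \ft : F^m(t) = t \text{ for some } m \geq 1\}$, the subgroup of \emph{periodic} elements. Any weight $\alpha$ maps $A$ into $k_\alpha$. We show that the image is large.

\begin{proposition}\label{p:periodic}
For every weight $\alpha$, there are $c_1, \dots, c_n \in k_\alpha^\times$ with $k_\alpha = c_1\alpha(A) + \dots + c_n\alpha(A)$.
\end{proposition}
\begin{proof}
Choose $c_1, \dots, c_n \in k_\alpha^\times$, with $n \geq 0$ maximal, such that
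\[\psi\colon \ft^{\oplus n} \to \bK_\alpha, \qquad (t_1, \dots, t_n) \mapsto \sum_j c_j\alpha(t_j)\]
has finite kernel. There is a maximal $n$ since $n \dim \ft \leq \dim \bK_\alpha$. Let $W$ be the image of $\psi$. Whenever all $c_j$ lie in $\bF_{q^m}$, one has:
\begin{equation}\label{e:equivariant}
\psi(F^m t_1, \dots, F^m t_n) = \psi(t_1, \dots, t_n)^{q^m}.
\end{equation}

We claim $W = \bK_\alpha$. Let $c \in k_\alpha^\times$ and $U = \{t \in \ft : c\alpha(t) \in W\}$. If $U$ were finite, we could append $c$ to the $c_j$; so $U$ is infinite. If $\bF_{q^m}$ contains $c$ and all $c_j$, then $U$ is stable under $F^m$ by~\eqref{e:equivariant}. Hence $U = \ft$ by~\eqref{e:minimal}. This shows that $W$ is the $k_\alpha$-span of $\alpha(\ft) \neq 0$. The claim follows from Fact~\ref{f:fields}.

Now let $a \in k_\alpha$, and take $m$ such that $\bF_{q^m}$ contains $a$ and all $c_j$. The fibre $\psi^{-1}(a)$ is finite and non-empty. By~\eqref{e:equivariant}, the injective map $F^m$ permutes it. So it lies in $A^{\oplus n}$, and $a \in \sum_j c_j\alpha(A)$.
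\end{proof}

\subsection{Pairings of weight spaces}\label{s:pairings}

Let $\bK$ be a field. Say that a map $b\colon M \times N \to \bK$ has \emph{finite type} if it can be written $b(x, y) = \sum_{i=1}^n f_i(x)g_i(y)$ for some functions $f_i$, $g_i$ with values in $\bK$. This holds if and only if the functions $b(x, \cdot)$ span a finite-dimensional $\bK$-vector space, and if and only if the functions $b(\cdot, y)$ do.

\begin{proposition}\label{p:pairing}
Let $M$, $N$ be restricted $\ft$-modules and $\gamma$ be a weight.
\begin{enumerate}
\item\label{p:pairing:forms}
The additive maps $f\colon N \to \bK_\gamma$ satisfying $f(ty) = \gamma(t)f(y)$ for all $t \in \ft$ and $y \in N$ form a finite-dimensional $\bK_\gamma$-vector space.
\item\label{p:pairing:finite}
Let $b\colon M \times N \to \bK_\gamma$ be definable and bi-additive. Suppose that for all $t \in \ft$, $x \in M$ and $y \in N$:
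\begin{equation}\label{e:Leibniz}
\gamma(t)\, b(x, y) = b(tx, y) + b(x, ty).
\end{equation}
Then $b$ has finite type.
\end{enumerate}
\end{proposition}
\begin{proof}
For~\ref{p:pairing:forms}, write $\ft N = \ft y_1 + \dots + \ft y_r$. If $f$ kills all $y_j$, then it kills $\ft N$, so $\gamma(t)f(y) = 0$ for all $t$ and $y$. As $\gamma \neq 0$, this forces $f = 0$. So the dimension is at most $r$.

For~\ref{p:pairing:finite}, decompose $M$ and $N$ by Proposition~\ref{p:weights}. By bi-additivity we may treat each pair of summands separately. If $x \in M_0$, then $b(x, \cdot)$ lies in the space of~\ref{p:pairing:forms}. So $b$ has finite type on $M_0 \times N$, and by symmetry on $M \times N_0$. We may therefore assume $M = \bK_\alpha$ and $N = \bK_\beta$ for weights $\alpha$ and $\beta$.

Write $k = k_\gamma$. Let $\Sigma$ be the set of pairs $(\sigma, \tau)$ of field isomorphisms $\sigma\colon k_\alpha \to k$ and $\tau\colon k_\beta \to k$ such that:
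\[\sigma(\alpha(t)) + \tau(\beta(t)) = \gamma(t) \quad\text{for all } t \in A.\]

\begin{step}\label{st:Sigma}
$\Sigma$ has at most four elements.
\end{step}
\begin{proof}
We may suppose $\Sigma \neq \emptyset$. Use one of its elements to identify $k_\alpha$ and $k_\beta$ with $k$, and restrict the three weights to $A$. Now $\Sigma \subseteq \Aut(k)^2$ contains $(1, 1)$, and $\alpha + \beta = \gamma$. By Proposition~\ref{p:periodic}, Lemma~\ref{l:Dedekind} applies to each of $\alpha(A)$, $\beta(A)$, $\gamma(A)$. In particular, an automorphism is determined by its restriction to any of them. So an element of $\Sigma$ is determined by either of its coordinates.

Fix $(\sigma, \tau) \in \Sigma$ other than $(1, 1)$, if there is one. Then $\sigma \neq \tau$: otherwise $\sigma\gamma = \sigma\alpha + \tau\beta = \gamma$, and $\sigma = \tau = 1$.

Let $(\sigma', \tau')$ be any third element of $\Sigma$. One has:
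\[(\sigma - 1)\alpha + (\tau - 1)\beta = 0 \qquad\text{and}\qquad (\sigma' - 1)\alpha + (\tau' - 1)\beta = 0.\]
Apply $\tau' - 1$ to the first equation and $\tau - 1$ to the second, then subtract. Since $\Aut(k)$ is abelian, $\beta$ disappears:
\[(\sigma\tau' - \sigma - \tau' - \sigma'\tau + \sigma' + \tau)\,\alpha = 0.\]
By Lemma~\ref{l:Dedekind}, $\sigma$ must coincide with one of the five other automorphisms displayed. It is not $\sigma\tau'$, since $\tau' \neq 1$. It is neither $\sigma'$ nor $\tau$. Therefore $\tau' = \sigma$ or $\sigma' = \sigma\tau^{-1}$, and each case determines $(\sigma', \tau')$.
\end{proof}

\begin{step}\label{st:decomposition}
One has $b = \sum_{(\sigma, \tau) \in \Sigma} b_{\sigma, \tau}$, where each $b_{\sigma, \tau}$ is definable, bi-additive, and satisfies $b_{\sigma, \tau}(x, cy) = \tau(c)\, b_{\sigma, \tau}(x, y)$ for $c \in k_\beta$.
\end{step}
\begin{proof}
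Let $\Lambda = k \otimes k_\alpha \otimes k_\beta$, with tensor products over $\bF_p$; it is a commutative $k$-algebra through the first factor. It acts on the group of definable bi-additive maps $b'\colon \bK_\alpha \times \bK_\beta \to \bK_\gamma$ by:
\[\big((c_0 \otimes c_1 \otimes c_2)\cdot b'\big)(x, y) = c_0\, b'(c_1x, c_2y).\]
By~\eqref{e:Leibniz}, $b$ is killed by the ideal $I$ generated by the elements
\[\gamma(t) \otimes 1 \otimes 1 - 1 \otimes \alpha(t) \otimes 1 - 1 \otimes 1 \otimes \beta(t), \qquad t \in A.\]

If $E \subseteq k_\alpha$ and $E' \subseteq k_\beta$ are finite subfields, then $k \otimes E \otimes E'$ is a finite product of copies of $k$. So $\Lambda$, and hence $\Lambda/I$, is a directed union of such products. Thus $\Lambda/I$ is reduced and integral over $k$. As $k$ is algebraically closed, the prime ideals of $\Lambda/I$ are the kernels of the $k$-algebra morphisms $\Lambda/I \to k$. These morphisms are exactly the maps $c_0 \otimes c_1 \otimes c_2 \mapsto c_0\sigma(c_1)\tau(c_2)$ with $(\sigma, \tau) \in \Sigma$.

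By Step~\ref{st:Sigma} and the Chinese remainder theorem, $\Lambda/I \simeq k^\Sigma$ (the zero ring if $\Sigma$ is empty). Let $e_{\sigma, \tau}$ be the primitive idempotents, and $b_{\sigma, \tau} = e_{\sigma, \tau}\cdot b$. These maps add up to $b$. They have the required property since $(1 \otimes 1 \otimes c)\,e_{\sigma, \tau} = \tau(c)\,e_{\sigma, \tau}$.
\end{proof}

To conclude, fix $(\sigma, \tau) \in \Sigma$. Consider the $\bK_\gamma$-vector space of definable additive maps $f\colon \bK_\beta \to \bK_\gamma$ with $f(cy) = \tau(c)f(y)$ for $c \in k_\beta$. If $f(1) = 0$, then $\ker f$ is a non-zero definable $k_\beta$-subspace of $\bK_\beta$, so $f = 0$ by Fact~\ref{f:fields}. Hence this space has dimension at most $1$. It contains every $b_{\sigma, \tau}(x, \cdot)$. So each $b_{\sigma, \tau}$ has finite type, and so does $b$.
\end{proof}

\subsection{The polynomial identity}\label{s:identity}

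\begin{proposition}\label{p:identity}
$R$ satisfies a standard identity.
\end{proposition}
\begin{proof}
Since $\ft V \neq 0$, Proposition~\ref{p:weights} provides a weight $\gamma$ and a summand of $V$ isomorphic to $\bK_\gamma$. Let $\varphi\colon V \to \bK_\gamma$ be the projection. It is non-zero, definable, additive, and $\varphi(tv) = \gamma(t)\varphi(v)$.

Let $V^*$ be the $\bK_\gamma$-vector space of all definable additive maps $V \to \bK_\gamma$. The ring $R$ acts $\bK_\gamma$-linearly on it, from the right, by $fr = f \circ r$.

\begin{step}\label{st:Frattini}
$\fn = \fh + C_\fn(\ft)$.
\end{step}
\begin{proof}
Apply Proposition~\ref{p:weights} to $\fh$. It gives a polynomial $\varepsilon$ without constant term in operators $\ad_t$, $t \in \ft$, which acts as the identity on $[\ft, \fh]$. The same polynomial acts on $\fn$, and maps it into the ideal $\fh$.

Let $x \in \fn$ and $t \in \ft$. Write $t = s^q$ with $s \in \ft$. As $q \geq 2$, one has $[t, x] = \ad_s^q x \in [\ft, \fh]$. Hence $[t, x - \varepsilon x] = (1 - \varepsilon)[t, x] = 0$, and $x = \varepsilon x + (x - \varepsilon x)$ is the desired decomposition.
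\end{proof}

\begin{step}\label{st:orbit}
$\varphi\fn$ spans a finite-dimensional subspace of $V^*$.
\end{step}
\begin{proof}
Define $b\colon \fh \times V \to \bK_\gamma$ by $b(x, v) = \varphi(xv)$. For $t \in \ft$:
\[\gamma(t)\,b(x, v) = \varphi(txv) = b([t, x], v) + b(x, tv).\]
By Proposition~\ref{p:pairing}\ref{p:pairing:finite}, $\varphi\fh$ spans a finite-dimensional space. If $x \in C_\fn(\ft)$, then $(\varphi x)(tv) = \gamma(t)(\varphi x)(v)$. So $\varphi C_\fn(\ft)$ also spans a finite-dimensional space, by Proposition~\ref{p:pairing}\ref{p:pairing:forms}. Now use Step~\ref{st:Frattini}.
\end{proof}

\begin{step}\label{st:PBW}
$\varphi$ lies in a finite-dimensional, $R$-invariant subspace $W \leq V^*$.
\end{step}
\begin{proof}
Let $L$ be the $\bK_\gamma$-span of the operators induced by $\fn$ on $V^*$. Since $\fn$ is closed under brackets and $p$-th powers, so is $L$, by Fact~\ref{f:Jacobson}\ref{f:formulas}. The unital $\bK_\gamma$-algebra $\mathcal{A}$ generated by $L$ contains the image of $R$, because $\fg \leq \fn$. So $W = \varphi\mathcal{A}$ is $R$-invariant and contains $\varphi$.

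By Step~\ref{st:orbit}, the subspace $L_\varphi = \{y \in L : \varphi y = 0\}$ has finite codimension $m$ in $L$. Take an ordered basis of $L$ made of a basis of $L_\varphi$ followed by $y_1, \dots, y_m$. By Fact~\ref{f:Jacobson}\ref{f:PBW}, $\mathcal{A}$ is spanned by ordered monomials with exponents $< p$. A monomial involving a basis element from $L_\varphi$ begins with one, and so kills $\varphi$. Hence $W$ is spanned by the $p^m$ vectors $\varphi y_1^{a_1}\cdots y_m^{a_m}$ with $0 \leq a_i < p$.
\end{proof}

Let $W^\perp = \bigcap_{f \in W}\ker f$. This subgroup of $V$ is definable and $\fg$-invariant. It is proper as $\varphi \neq 0$, so it is finite. If $r \in R$ kills $W$, then the connected group $rV$ lies in $W^\perp$, whence $r = 0$. Thus $R$ acts faithfully on $W$. It therefore embeds into a matrix algebra over $\bK_\gamma$, and satisfies a standard identity.
\end{proof}

By Lemma~\ref{l:PI}\ref{l:PI:linear}, Theorem~\ref{t:linear} is proved.

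\subsection{Simple Lie rings}\label{s:simple}

We drop the notation and the standing assumptions of the previous proof.

\begin{theorem}\label{t:simple}
Let $\fg$ be an infinite simple Lie ring of finite Morley rank. Then $\fg$ is a finite-dimensional Lie algebra over a definable, algebraically closed field $\bK$, with definable scalar multiplication. Moreover $\ad \fg$ generates the unital ring $\End_\bK(\fg)$.
\end{theorem}
\begin{proof}
Being infinite and simple, $\fg$ is connected and non-abelian, hence centreless. So the adjoint module is faithful and irreducible, and Theorem~\ref{t:linear} applies to it. For $\lambda \in \bK$ one gets $[x, \lambda y] = \lambda[x, y]$. By antisymmetry the bracket is $\bK$-bilinear.
\end{proof}

\begin{remark}
Finiteness of the rank cannot be dropped. Equip a differentially closed field of characteristic $0$ with the bracket $[x, y] = xy' - x'y$. This Lie ring has Morley rank at most $\omega$. For $x \neq 0$ the map $\ad_x$ is onto, since linear differential equations have solutions; so the Lie ring is simple. But $\ad_x$ is not injective, so this is not a finite-dimensional Lie algebra over any field.
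\end{remark}

\begin{corollary}\label{c:classification}
Let $\fg$ be an infinite simple Lie ring of finite Morley rank $d$ and characteristic $p > 0$. Let $\bK$ be as in Theorem~\ref{t:simple}.
\begin{enumerate}
\item
If $p \geq 5$, then $\fg$ has Lie-Chevalley, Lie-Cartan, or (for $p = 5$) Melikian type over $\bK$.
\item
If $p > d$, then $\fg$ has Lie-Chevalley type.
\item
If $d \leq 6$, then either $\ldim_\bK\fg = 3$ and $d \in \{3, 6\}$, or $d = p = 5$ and $\fg \simeq W(1; \underline{1})$. In particular $d \notin \{1, 2, 4\}$, whatever $p$ is.
\end{enumerate}
\end{corollary}
\begin{proof}
The $\bK$-algebra $\fg$ is simple, and $d = \dim\bK \cdot \ldim_\bK\fg \geq \ldim_\bK\fg \geq 3$. In particular $p > d$ implies $p \geq 5$ and $\ldim_\bK\fg < p$. Apply Facts~\ref{f:BPSW} and~\ref{f:Strade}.
\end{proof}

The bound in (ii) is sharp: over a pure algebraically closed field of characteristic $p \geq 5$, the Witt algebra has rank $p$.

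\begin{corollary}\label{c:Reineke}
Let $\fg \neq 0$ be a connected Lie ring of finite Morley rank.
\begin{enumerate}
\item
$\fg$ has an infinite, definable, connected, abelian subring.
\item
For every $x \in \fg$, the centraliser $C_\fg(x)$ is infinite.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $I \trianglelefteq \fg$ be proper, definable, connected, and of maximal rank as such. Let $\fg_1 = \fg/I$, and suppose it is non-abelian. Then $Z(\fg_1)$ is finite. For $y \notin Z(\fg_1)$, the ideal generated by $[\fg_1, y]$ is definable, connected and non-zero, so it is $\fg_1$. Hence $\fg_1/Z(\fg_1)$ is infinite and simple, and Theorem~\ref{t:simple} applies to it.
\begin{enumerate}
\item
We may suppose that all proper definable subrings of $\fg$ are finite; then $\fg_1 = \fg$. If $\fg$ is non-abelian, the preimage of a line of $\fg/Z(\fg)$ is an infinite, proper, definable subring, a contradiction.
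\item
By the above, $\fg$ has a non-zero quotient which is abelian or a finite-dimensional Lie algebra. On that quotient $\ad_x$ is not onto, because $[x, x] = 0$. So $[x, \fg] < \fg$. By connectedness, $\dim C_\fg(x) = \dim\fg - \dim [x, \fg] > 0$.
\qedhere
\end{enumerate}
\end{proof}

If $U$ is a matrix representation of a Lie algebra over $\bK$ and $\sigma \in \Aut(\bK)$, let $U^\sigma$ be the Lie ring representation obtained by applying $\sigma$ to all matrix entries.

\begin{corollary}\label{c:Steinberg}
In finite Morley rank, let $\fg$ be an infinite simple Lie ring of characteristic $p > 0$, with field $\bK$. Let $V$ be an irreducible module with non-trivial action. Then, definably,
\[V \simeq U_1^{\sigma_1} \otimes_\bK \dots \otimes_\bK U_m^{\sigma_m},\]
where the $U_i$ are finite-dimensional irreducible representations of the $\bK$-algebra $\fg$ and the $\sigma_i$ are distinct definable automorphisms of $\bK$.
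\end{corollary}
\begin{proof}
The action is faithful. Theorem~\ref{t:linear} gives a definable, algebraically closed field $\bL$, necessarily of characteristic $p$, and a definable Lie ring embedding $\rho\colon \fg \to \fgl_\bL(V)$. Let $\fs$ be the $\bL$-span of $\rho(\fg)$, and $C = \bL \otimes_{\bF_p} \bK$. Then $\rho$ extends to a surjective morphism of Lie algebras over $\bL$:
\[C \otimes_\bK \fg = \bL \otimes_{\bF_p} \fg \longrightarrow \fs.\]
By Theorem~\ref{t:simple}, its kernel is invariant under $\bL \otimes_{\bF_p} \End_\bK(\fg)$, a full matrix ring over $C$. So the kernel is $J \otimes_\bK \fg$ for an ideal $J$ of $C$, and $\ldim_\bL(C/J)$ is finite.

In $C/J$, every element is a $p$-th power and nilpotent elements have bounded index. Hence $C/J$ is reduced, and $C/J \simeq \bL^m$. The factors correspond to distinct embeddings $\sigma_i\colon \bK \to \bL$, and $\fs \simeq \bigoplus_i \bL \otimes_{\bK, \sigma_i} \fg$.

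The projections onto these summands are $\bL$-linear, so the components $\rho_i$ of $\rho$ are definable. As $\rho_i(\lambda x) = \sigma_i(\lambda)\rho_i(x)$, each $\sigma_i$ is definable, hence onto by Fact~\ref{f:fields}. Identify $\bL$ with $\bK$ through $\sigma_1$. Over an algebraically closed field, a finite-dimensional irreducible representation of a direct sum of Lie algebras is a tensor product of irreducible representations of the summands. Applying this to $\fs$ and $V$ gives the isomorphism, which is linear and therefore definable.
\end{proof}

\begin{remark}
The image of $\fg$ need not be a $\bK$-subspace of $\fgl_\bK(V)$. For odd $p$, let $\fsl_2(\bK)$ act on $\bK^2 \otimes (\bK^2)^\sigma$, with $\sigma$ the Frobenius map. The module is irreducible, and the image spans a space of linear dimension $6$. So the first part of \cite[Question~6]{DT23} holds and the second fails.
\end{remark}

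\section{Appendix: questions}\label{S:questions}

\subsection*{Model theory}

The proof relies on the descending chain condition and on Morley degree. It also needs every infinite definable field of characteristic $p$ to contain $\overline{\bF}_p$. None of these is guaranteed in the setting of \cite{Inv25}.

\begin{question}
In a finite-dimensional theory, is every infinite, definable, connected, simple Lie ring a finite-dimensional Lie algebra over a definable field?
\end{question}

\subsection*{Groups}

Theorem~\ref{t:linear} makes no structural assumption on $\fg$. Its group analogue is known for simple algebraic groups \cite{Bor20}. For abstract groups we see no substitute for the $p$-envelope.

\begin{question}
In finite Morley rank, let an infinite connected group act definably, faithfully and irreducibly on a connected elementary abelian $p$-group. Does the enveloping ring satisfy a polynomial identity?
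\end{question}

\end{document}
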